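\documentclass[twoside,reqno]{amsart}
\usepackage{amssymb,amsmath,amsfonts,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\HH}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Dc}{\mathcal D}
\newcommand{\p}{\partial}
\newcommand{\vv}{{\bf v}}
\newcommand{\Bb}{{\bf B}}
\newcommand{\Hb}{{\bf H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Breaking of surface waves]{Breaking of small-amplitude surface waves\\ on the plasma-vacuum interface}
\author{Claude}
\date{Autonomous unpublished manuscript}

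\begin{document}

\begin{abstract}
We consider the free boundary problem for an ideal incompressible plasma next to a vacuum, in which the magnetic field obeys the pre-Maxwell equations. We prove that every flat equilibrium with constant, non-collinear magnetic fields has arbitrarily small smooth perturbations that become singular in finite time. The interface remains a graph of small slope and the fields remain uniformly close to the equilibrium, but the curvature blows up at the rate $(T-t)^{-1}$.

The singularity is asymptotically self-similar. Its profile is an analytic self-similar solution of the amplitude equation for weakly nonlinear surface waves, which we construct by a fixed point argument for positive measures.
\end{abstract}

\maketitle

\section{Introduction}

A magnetically confined plasma is classically modelled as a perfectly conducting fluid separated from a vacuum by a free interface $\Gamma(t)$, see \cite{BFKK}. The magnetic fields $\Bb$ in the plasma and $\Hb$ in the vacuum are tangent to the interface, and the total pressure is continuous across it.

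The short-time theory of this problem is well developed under the stability condition
\begin{equation}\label{stab}
\Bb\times\Hb\neq0\qquad\text{on }\Gamma(t),
\end{equation}
introduced by Trakhinin \cite{Tr}. Local existence was proved by Secchi and Trakhinin \cite{ST} for compressible plasmas. For incompressible plasmas the linearized problem was solved in \cite{MTT} and the nonlinear one in \cite{SWZ}.

A stable flat interface carries surface waves which neither disperse nor decay. Nonlinear effects on a wave of slope $\eps$ therefore accumulate over times of order $\eps^{-1}$. Secchi \cite{Se} analysed them by a formal expansion, in two dimensions and with the Maxwell equations in the vacuum, and found for the displacement of the interface the amplitude equation
\begin{equation}\label{HIZ}
\vphi_\tau=\tfrac12\HH[\Phi^2]_{xx}+\Phi\vphi_{xx},\qquad \Phi=\HH\vphi .
\end{equation}
Here $\HH$ is the Hilbert transform, with symbol $-i\sgn k$. (Our sign is opposite to that of \cite{Se} because we place the plasma below the interface.) The same equation had been obtained for Rayleigh waves \cite{HIZ} and for current-vortex sheets \cite{AH}; for the latter, expansions of arbitrary order are constructed in \cite{PC}. It is locally well posed \cite{Hu,Se}, and computations \cite{AH,HIZ} indicate that its solutions become singular.

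The question behind these computations is whether the interface itself becomes singular. Breakdown for \eqref{HIZ} does not settle it. Indeed, as recalled in \cite{Se}, the computations suggest an unbounded slope, and the expansion leading to \eqref{HIZ} would then lose its validity. Moreover, when the vacuum field is zero and the plasma field is not, Cai \cite{Cai} has proved that small localized two-dimensional perturbations stay smooth for all time.

The singularities known to us for the incompressible plasma-vacuum problem are self-intersections of the interface, far from equilibrium \cite{CEH,LY1}, modelled on the splash of water waves \cite{CCFGG}. For the free boundary Euler equations, curvature blow up has been obtained in the collapse of a cavity \cite{LY2}. A different scenario, in which the curvature becomes infinite while the slope stays small, was observed numerically by Kochurin, Zubareva and Zubarev \cite{Ko,KZZ} for a dielectric liquid in a tangential electric field.

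We prove that this scenario occurs for the exact incompressible plasma-vacuum problem with pre-Maxwell dynamics, near every flat constant equilibrium satisfying \eqref{stab}. For each small $\eps$ we find a smooth, compactly supported wave of size $\eps$, independent of the coordinate along the plasma field, which breaks at a time $T$ of order $\eps^{-1}$. The slope and the perturbations of the fields remain small in a H\"older norm. The curvature, as a function of arclength $\al$, behaves like
\[
\kappa(\al,t)\approx\frac{\rm const}{T-t}\;W_*\!\left(\frac{\al}{(1-t/T)^{1/(1-\ga)}}\right),\qquad \frac16\le\ga\le\frac37 ,
\]
where $W_*$ is the curvature of a self-similar solution of \eqref{HIZ}. To our knowledge, this is the first proof of singularity formation from small data for this problem, and the first construction of a smooth self-similar profile for \eqref{HIZ}.

The key point is the inequality $\ga>0$. It means that the variation of the slope across the collapsing region tends to zero, so that \eqref{HIZ} becomes more accurate as the singularity is approached. To find $W_*$ we describe it by its complex singularities on the imaginary axis, as Bessis and Fournier \cite{BF} did for the Burgers equation. The profile equation then becomes a fixed point problem which preserves positivity, and two moment identities locate $\ga$. Schauder's theorem has been applied, in a different setting, to profiles of the generalized Constantin--Lax--Majda equation in \cite{HQWW}.

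For the passage to the full problem we borrow several tools. We use the tangent angle and arclength variables of \cite{HLS} and Wu's commutator identities \cite{Wu}. Finitely many unstable modes are removed by a topological argument, as in \cite{MRRS}, after a splitting of the perturbation due to Chen and Hou \cite{CH}. The wave travelling in the opposite direction is controlled by Alinhac's ghost weight \cite{Al}.

We do not treat the displacement current, nor a nonzero plasma field parallel to the vacuum field, both of which are allowed in the formal analysis of \cite{Se}. Our data depend on finitely many parameters that have to be adjusted, and we do not prove that the blow up is stable.

Sec.~\ref{pbm} contains the formulation of the problem and the main result, Theorem~\ref{main}. In Sec.~\ref{interface} we reduce the problem to the interface, and in Sec.~\ref{second} we extract the quadratic part of the reduced equations. The profile is constructed in Sec.~\ref{profile}, see Theorem~\ref{prof}, and the equation linearized about it is studied in Sec.~\ref{linear}. Theorem~\ref{main} is proved in Sec.~\ref{blowup}. Some kernel estimates are collected in the Appendix.

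\section{The plasma-vacuum interface problem}\label{pbm}

Let $\Gamma(t)=\{x_2=\zeta\}\subset\R^3$. In the plasma region $\{x_2<\zeta\}$ the velocity $\vv$, the magnetic field $\Bb$ and the total pressure $q$ satisfy
\begin{equation}\label{mhd}
\begin{cases}
\p_t\vv+(\vv\cdot\nabla)\vv-(\Bb\cdot\nabla)\Bb+\nabla q=0,\\
\p_t\Bb+(\vv\cdot\nabla)\Bb-(\Bb\cdot\nabla)\vv=0,\\
\dv\vv=\dv\Bb=0 .
\end{cases}
\end{equation}
In the vacuum region $\{x_2>\zeta\}$ we have
\begin{equation}\label{vac}
\nabla\times\Hb=0,\qquad\dv\Hb=0 ,
\end{equation}
and on $\Gamma(t)$, with ${\bf N}=\nabla(x_2-\zeta)$,
\begin{equation}\label{bc}
\p_t\zeta=\vv\cdot{\bf N},\qquad q=\tfrac12|\Hb|^2,\qquad \Bb\cdot{\bf N}=\Hb\cdot{\bf N}=0 .
\end{equation}

Consider an equilibrium with $\zeta=0$ and constant tangential fields $\vv^0,\Bb^0,\Hb^0$, and assume that $\Hb^0\notin\R\Bb^0$. This covers \eqref{stab}, and also the case $\Bb^0=0\neq\Hb^0$. After a Galilean transformation, a rotation about the $x_2$-axis and a change of units,
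\begin{equation}\label{equil}
\vv^0=0,\qquad\Bb^0=(0,0,B_3^0),\qquad\Hb^0=(1,0,H_3^0).
\end{equation}

We work with solutions independent of $x_3$ such that $\Bb=\Bb^0$, $v_3=0$, $H_3=H_3^0$, and such that $v_1-iv_2$ and $\log(H_1-iH_2)$ are holomorphic functions of $x_1+ix_2$, belonging to the $L^2$ Hardy spaces of the two regions. We call them \emph{planar solutions}. For such fields \eqref{mhd} and \eqref{vac} hold automatically, with $q$ given by Bernoulli's law.

We parametrize the interface in the complex plane by arclength, $z=z(\al,t)$, and write
\[
z_\al=e^{i\theta},\qquad\kappa=\theta_\al,\qquad u=(v_1+iv_2)|_\Gamma=(U+iV)e^{i\theta},\qquad (H_1+iH_2)|_\Gamma=he^{i\theta}.
\]
The point $\al=0$ starts at $x_1=0$ and moves with tangential velocity $U+h$. A planar solution is \emph{smooth} if $(\theta,V)$ is continuous in time with values in every Sobolev space $H^N(\R)$. As we shall see, the initial conditions
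\begin{equation}\label{data}
\zeta(x_1,0)=\eps\vphi(x_1),\qquad\p_t\zeta(x_1,0)=-\eps\vphi'(x_1),\qquad\vphi\in C_c^\infty(\R),
\end{equation}
determine a unique local smooth planar solution when $\eps$ is small.

\begin{theorem}\label{main}
There exist $\ga\in[\frac16,\frac37]$, $\sigma>0$, an integer $J$ and a nonzero, odd, real analytic function $W_*$, vanishing at infinity, with the following property. For every $\eta>0$ there are $\vphi_0,\dots,\vphi_J\in C_c^\infty(\R)$ and $\eps_0>0$ such that, if $0<\eps\le\eps_0$ and $\psi\in C_c^\infty(\R)$ with $\|\psi\|_{H^9}\le\eps_0$, then for some $a\in\R^J$, $|a|\le1$, the planar solution of \eqref{mhd}--\eqref{data} with
\[
\vphi=\vphi_0+\psi+\sum_{j=1}^Ja_j\vphi_j
\]
is smooth on $[0,T)$, where $T=\dfrac1{(1-\ga)\eps}$, and satisfies:
\begin{enumerate}
\item $\displaystyle\sup_{0\le t<T}\|(\theta,u,\log h)(\cdot,t)\|_{C^\sigma(\R)}\le\eta$;
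\item the limit $h_*=\lim_{t\to T}h(0,t)$ exists and, uniformly in $\xi\in\R$,
\[
\lim_{t\to T}\,(T-t)\,\kappa\Big((1-t/T)^{\frac1{1-\ga}}\xi,\,t\Big)=\frac{W_*(\xi)}{2(1-\ga)h_*}\,.
\]
\end{enumerate}
\end{theorem}

By (1) and the maximum principle, $\vv$ and $\Hb-\Hb^0$ are uniformly small in their domains up to time $T$. The proof also shows that $\nabla\vv$ and $\nabla\Hb$ blow up at the same rate as the curvature.

\section{The equations on the interface}\label{interface}

\subsection{The Cauchy integral}
We write $\|\cdot\|_p$ for the norm of $L^p(\R)$, and set
\[
\Cc_0f(\al)=\frac1\pi\,{\rm p.v.}\!\int\frac{f(\be)\,z_\al(\be)}{z(\al)-z(\be)}\,d\be,\qquad
\Cc_j=z_\al^j\,\Cc_0\,z_\al^{-j}=\HH+\Kc_j,\quad j=0,1,2.
\]
We use the following classical facts, see \cite{Ca} and \cite[Chapters 9 and 12]{MC}. For $\|\theta\|_\infty$ small, $\Cc_0$ is bounded on $L^2$, depends analytically on $\theta\in L^\infty$, and satisfies $\Cc_0^2=-1$. The kernels of $\Cc_0-i$ and $\Cc_0+i$ are the traces of the Hardy spaces of the lower and of the upper region, respectively. We fix $\eta_0\le\frac1{10}$ such that all this holds, and $\|\Kc_j\|_{L^2\to L^2}\le\frac14$, for $\|\theta\|_\infty\le\eta_0$.

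The traces of a planar solution thus satisfy
\begin{equation}\label{hol}
(\Cc_1-i)(U-iV)=0,\qquad(\Cc_0+i)(\log h-i\theta)=0 .
\end{equation}
The imaginary parts of these equations are
\begin{equation}\label{Uh}
U=-\HH V+\im\Kc_1(U-iV),\qquad\log h=\HH\theta-\im\Kc_0(\log h-i\theta),
\end{equation}
and they determine $U,\log h\in L^2$ in terms of $(\theta,V)$. Conversely, \eqref{Uh} implies \eqref{hol}. Indeed, each left-hand side $f$ in \eqref{hol} is then real and is annihilated by one of the operators $\Cc_j\pm i$. Since $\|(\HH\pm i)f\|_2=\sqrt2\|f\|_2$ for real $f$, we get $f=0$.

\subsection{The evolution equations}
With our parametrization, the kinematic condition reads
\begin{equation}\label{zt}
z_t=(A+iV)e^{i\theta},\qquad A=U(0,t)+h(0,t)+\int_0^\al V\kappa\,d\al' .
\end{equation}
The material derivative is $D=\p_t+(U-A)\p_\al$, so that $Dz=u$. We introduce
\[
m+i\om=e^{-i\theta}u_\al,\qquad g=\p_\al\log h,\qquad d=D\log h .
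\]
Then $m=(U-A)_\al$, $\om=V_\al+U\kappa=D\theta$ and $[D,\p_\al]=-m\p_\al$. Differentiating under the integral sign and integrating by parts gives, as in \cite{Wu},
\[
\p_\al\Cc_0=\Cc_1\p_\al,\qquad[D,\Cc_0]f=[u,\Cc_0](\bar z_\al f_\al).
\]
Applying these identities to $\bar u$ and to $\log h-i\theta$, we obtain
\begin{gather}
(\Cc_2-i)(m-i\om)=0,\qquad(\Cc_1+i)(g-i\kappa)=0,\label{mg}\\
(\Cc_0+i)(d-i\om)=-[u,\Cc_0]\big(\bar z_\al(g-i\kappa)\big),\label{d}\\
(\Cc_1-i)(f_1+if_2)=[u,\Cc_1]\bar u_\al,\qquad\text{where }Du=(-f_1+if_2)e^{i\theta}.\label{acc}
\end{gather}

Since $Du=-\nabla q$, and since $q$ is defined up to a function of time, the pressure condition in \eqref{bc} is equivalent to $f_1=h^2g$. Define the real function $n\in L^2$ by
\begin{equation}\label{n}
n-\im\Kc_1n=\re\Big\{[u,\Cc_1]\bar u_\al+\big([h^2,\Cc_1]+h^2(\overline{\Kc}_1-\Kc_1)\big)(g+i\kappa)\Big\},
\end{equation}
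where a bar over an operator conjugates its kernel. By \eqref{mg} we have $\overline\Cc_1(g+i\kappa)=i(g+i\kappa)$. Hence \eqref{n} says that the real part of \eqref{acc} is satisfied by $(h^2g,\,h^2\kappa+n)$ in place of $(f_1,f_2)$. Subtracting,
\[
(\HH+\re\Kc_1)(f_1-h^2g)+(1-\im\Kc_1)(f_2-h^2\kappa-n)=0 .
\]
Both operators are invertible on $L^2$, so the pressure condition is also equivalent to $f_2=h^2\kappa+n$. As $f_2=DV+U\om$, we conclude that, for $\|\theta\|_\infty\le\eta_0$, smooth planar solutions correspond exactly to smooth solutions of
\begin{equation}\label{red}
\begin{cases}
\theta_t=A\theta_\al+V_\al,\\
V_t=(h^2-U^2)\theta_\al+(A-2U)V_\al+n ,
\end{cases}
\end{equation}
with $U,h,A,n$ given by \eqref{Uh}, \eqref{zt}, \eqref{n}. For such solutions
\begin{equation}\label{Du}
Du=\big(-h^2g+i(h^2\kappa+n)\big)e^{i\theta}.
\end{equation}

\subsection{The kernels}
For an integer $j\ge0$ and a bounded function $E(\al,\be)$ we set
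\begin{gather*}
a_{[j]}(\al,\be)=\int_0^1\tau^ja\big(\be+\tau(\al-\be)\big)\,d\tau,\\
S_j^E(a,f)(\al)=\frac1\pi\int E(\al,\be)\,a_{[j]}(\al,\be)f(\be)\,d\be .
\end{gather*}
For $E=1$ we write $S_j$, and we put $P_j=\p_\al S_j$. Let $k$ and $\ell$ be the frequencies of $a$ and $f$, and $\tau=(k+\ell)/k$. Integrating first in $\be$, we see that $S_j$ and $P_j$ are the bilinear Fourier multipliers with symbols
\begin{equation}\label{symb}
\frac2{|k|}\,\tau^j\,{\bf 1}_{0<\tau<1}\qquad\text{and}\qquad2i\sgn(k)\,\tau^{j+1}\,{\bf 1}_{0<\tau<1} .
\end{equation}
In particular
\begin{equation}\label{ident}
S_0(a',f)=[a,\HH]f,\quad S_j(\HH a,\HH f)=S_j(a,f),\quad\p^lP_j(a,f)=P_{j+l}(\p^la,f).
\end{equation}

Let $Z=(z(\al)-z(\be))/(\al-\be)=(z_\al)_{[0]}$, so that $|Z-1|\le\eta_0$. A comparison of kernels gives
\begin{equation}\label{repr}
\begin{gathered}
\Kc_1=S_1^{1/Z}(z_{\al\al},\cdot),\quad\Kc_1-\Kc_0=S_0^{1/Z}(z_{\al\al},\cdot),\quad\Kc_2-\Kc_1=z_\al(\Kc_1-\Kc_0)\bar z_\al,\\
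[\phi,\Cc_j]=S_0^{E}(\phi_\al,\cdot)\qquad\text{with }E=z_\al(\al)^jz_\al(\be)^{1-j}/Z .
\end{gathered}
\end{equation}
In the Appendix we define seminorms $[E]_l$. For all the functions $E$ that we meet they are controlled by $\|(\kappa,g)\|_{H^l}$, and by $\|\kappa\|_{H^l}$ alone if $E$ does not involve $h$. Lemma~\ref{app} gives
\begin{align}
\|\p_\al S_j^E(a,f)\|_{H^{l-1}}&\le C\big(\|E\|_\infty+[E]_{l-1}\big)\|a\|_{H^l}\|f\|_2,\label{K1}\\
\|\p_\al S_j^E(a,f)\|_{H^{l}}&\le C\|E\|_\infty\|a\|_{H^l}\|\hat f\|_1+C\sum_{i=0}^l[E]_i\|a\|_{H^{l-i}}\|f\|_2 .\label{K2}
\end{align}

\begin{lemma}\label{lwp}
Suppose that the initial values of $(\theta,V)$ belong to every $H^N$ and satisfy $\|(\theta,u,\log h)\|_\infty\le\eta_0/2$. Then \eqref{red} has a unique smooth solution on a time interval which depends only on the $H^3$ norm of the data. The solution depends continuously on the data in the topology of $\bigcap_NH^N$.
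\end{lemma}

\begin{proof}
Let $N\ge2$ and $\theta\in H^N$. By \eqref{repr}--\eqref{K2}, the operators $\Kc_j$ map $L^2$ to $H^1$ and $H^1$ to $H^N$. Hence \eqref{Uh}, and then \eqref{n}, show that $(\theta,V)\mapsto(U,\log h,n)$ maps $H^N$ to $H^N$. Since $S_j^E(a,f)$ is linear in each of $E,a,f$, the same estimates show that this map is Lipschitz on bounded sets. For $N\ge3$ they also give
\[
\|(U,\log h,n)\|_{H^N}\le C\big(\|(\theta,V)\|_{H^{N-1}}\big)\,\|(\theta,V)\|_{H^N}.
\]
The coefficient $A$ is bounded, with $A_\al=V\kappa\in H^{N-1}$.

The principal part of \eqref{red} is symmetrized by ${\rm diag}(h^2-U^2,1)$, and $h^2-U^2\ge\frac12$. The symmetrizer has a bounded time derivative whenever $(\theta,V)$ is Lipschitz in time with values in $H^2$. Thus the usual iteration for symmetrizable hyperbolic systems \cite[Chapter 2]{Ma}, with $U,h,A,n$ taken from the previous iterate, is bounded in $H^3$ and contracts in $H^2$ for a short time. The displayed bound propagates the higher norms by induction on $N$. The $H^2$ estimate for differences gives uniqueness and, by interpolation, continuous dependence.
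\end{proof}

\section{The second order expansion}\label{second}

We introduce the characteristic variables and speeds
\[
p=h\kappa,\qquad W_\pm=p\mp\om,\qquad c_\pm=U-A\pm h,\qquad D_\pm=\p_t+c_\pm\p_\al .
\]
Note that $c_+(0,t)=0$ and $\p_\al c_\pm=m\pm hg$. We have $D\kappa=\om_\al-m\kappa$ and $D(m+i\om)=e^{-i\theta}(Du)_\al-(m+i\om)^2$. Together with \eqref{Du}, these give
\[
Dp=h\om_\al+(d-m)p,\qquad D\om=hp_\al+n_\al-2m\om ,
\]
and therefore
\begin{equation}\label{W}
D_\pm W_\pm=F_\pm:=(d-m)p\pm(2m\om-n_\al).
\end{equation}
We also record that
\begin{equation}\label{Dplus}
D_+\theta=W_-,\quad D_+\log h=d+hg,\quad D_+u=\big(h\,\p_\al c_-+i(hW_-+n)\big)e^{i\theta}.
\end{equation}
The quadratic part of $F_\pm$ will turn out to be
\[
Q_\pm(W_+,W_-)=2p\,\HH\om\mp2\big(\om\,\HH\om+P_0(\om,\om)+P_0(p,p)+P_1(p,p)\big),
\]
where $p=\frac12(W_++W_-)$ and $\om=\frac12(W_--W_+)$.

From now on $X=H^6(\R)$, and
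\[
\|f\|^2=\|f\|_2^2+\|\p^6f\|_2^2,\qquad\|e\|_Y=\|\hat e\|_1+\|e'\|_{H^5}.
\]
Clearly $\|e\|_Y\le C\|e\|$. Since the symbol of $P_j$ is bounded, Young's inequality gives
\begin{equation}\label{mult}
\|ef\|+\|P_j(e,f)\|+\|P_j(f,e)\|\le C\|e\|_Y\|f\| .
\end{equation}
In the next lemma only the derivatives of $\theta,u,h$ are assumed to be of size $\la$. This is essential, because nothing more will be true near the singularity.

\begin{lemma}\label{exp}
Consider a smooth solution at a fixed time, with $\|(\theta,u,\log h)\|_\infty\le\eta_0$ and $\|W_\pm\|\le M\la$ for some $0<\la\le1$. Then, with $C=C(M)$,
\begin{align}
\|(\kappa,g,u_\al,\p_\al c_\pm,n)\|&\le C\la,\label{e0}\\
\|\p_\al c_\pm\mp\HH W_\pm\|_Y&\le C\la^{3/2},\label{e1}\\
\|D_+(\theta,u,\log h)\|_\infty&\le C\big(\|W_-\|+\la^{3/2}\big),\label{e2}\\
\|F_\pm-Q_\pm(W_+,W_-)\|&\le C\la^{5/2}.\label{e3}
\end{align}
\end{lemma}

\begin{proof}
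The imaginary parts of \eqref{mg} and \eqref{d} read
\begin{equation}\label{im}
\begin{gathered}
m+\HH\om=\im\Kc_2(m-i\om),\qquad g-\HH\kappa=-\im\Kc_1(g-i\kappa),\\
d-\HH\om=-\im\big\{\Kc_0(d-i\om)+[u,\Cc_0](\bar z_\al(g-i\kappa))\big\}.
\end{gathered}
\end{equation}
Together with \eqref{n}, they show that $\kappa,m,g,d,n$ are $O(\la)$ in $L^2$. If $\kappa=O(\la)$ in $H^l$, then so is $g$, by \eqref{im} and \eqref{K1}. If moreover $l<6$, then $\kappa=p/h$ is $O(\la)$ in $H^{l+1}$. By induction, $\kappa$ and $g$ are $O(\la)$ in $X$. The same follows for $m$, $u_\al$ and $\p_\al c_\pm$, and $[E]_6\le C\la$ for all the functions $E$ below.

Call $e$ a \emph{remainder} if $\|e\|_2\le C\la$ and $\|e'\|_{H^5}\le C\la^2$. Since $\|\hat e\|_1^2\le C\|e\|_2\|e'\|_2$, a remainder satisfies $\|e\|_Y\le C\la^{3/2}$. By \eqref{n}, \eqref{im} and \eqref{K1}, the functions
\begin{equation}\label{rem}
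n,\qquad m+\HH\om,\qquad d-\HH\om,\qquad hg-\HH p=h(g-\HH\kappa)+S_0(h_\al,\kappa)
\end{equation}
are remainders. This proves \eqref{e0}, \eqref{e1} and, by \eqref{Dplus}, also \eqref{e2}.

It remains to expand $n_\al$. By \eqref{K2} and $\|\hat n\|_1\le C\la^{3/2}$ we have $\|\p_\al\Kc_1n\|\le C\la^{5/2}$. By \eqref{repr}, each of the four terms in braces in \eqref{n} has the form $S_j^E(\phi a,f)$, with $\phi$ bounded, with $\phi_\al,a,f=O(\la)$ in $X$, and with $\phi(\al)E(\al,\al)$ constant:
\[
\begin{array}{c|cccccc}
&j&a&f&\phi&E&\phi(\al)E(\al,\al)\\ \hline
{[u,\Cc_1]}&0&m+i\om&m-i\om&z_\al&z_\al(\al)\bar z_\al(\be)/Z&1\\
{[h^2,\Cc_1]}&0&hg&hg+ip&2h&z_\al(\al)/(h(\be)Z)&2\\
h^2\overline\Kc_1&1&p&hg+ip&-i\bar z_\al/h&h(\al)^2/(h(\be)\bar Z)&-i\\
-h^2\Kc_1&1&p&hg+ip&-iz_\al/h&h(\al)^2/(h(\be)Z)&-i
\end{array}
\]
For $l\le6$ we use successively \eqref{A2}, \eqref{A1} and \eqref{A3}. Up to errors $O(\la^3)$ in $L^2$,
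\begin{align*}
\p^{l+1}S_j^E(\phi a,f)&=E(\al,\al)P_{j+l}\big(\p^l(\phi a),f\big)\\
&=E(\al,\al)P_{j+l}(\phi\,\p^la,f)=\phi E(\al,\al)\,\p^lP_j(a,f).
\end{align*}
Summing and taking real parts, we find in $X$
\[
n_\al=P_0(m,m)+P_0(\om,\om)+2P_0(hg,hg)+2P_1(p,p)+O(\la^{5/2}).
\]
By \eqref{mult} and \eqref{rem}, we may replace $m,d,hg$ by $-\HH\om,\HH\om,\HH p$, here and in \eqref{W}, with an error $O(\la^{5/2})$. In view of \eqref{ident}, this is \eqref{e3}.
\end{proof}

Set $P=P_0+\frac12P_1$. For a wave travelling in one direction we have
\begin{equation}\label{Q0}
Q_+(W,0)=-W\,\HH W-P(W,W),\qquad Q_-(W,0)=P(W,W).
\end{equation}
The leading part of the equation for $W_+$ is therefore
\begin{equation}\label{amp}
W_t+(cW)_\al+P(W,W)=0,\qquad c_\al=\HH W .
\end{equation}
This is \eqref{HIZ} written for $W=2\vphi_{xx}$ and $c=2\Phi_x$. Indeed, \eqref{HIZ} gives $\Phi_\tau+\Phi_x^2+S_0(\Phi_x,\vphi_{xx})=0$, hence $c_\tau+cc_x+\frac12\HH S_1(W,W)=0$ by \eqref{symb}, and we apply $-\HH\p_x$ and use \eqref{ident}.

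\section{The self-similar profile}\label{profile}

The function $\delta^{\ga-1}W(\al/\delta)$, with $\dot\delta=-\delta^\ga$, solves \eqref{amp} if
\begin{equation}\label{ss}
(1-\ga)W+\xi W'+(cW)'+P(W,W)=0,\qquad c(\xi)=\int_0^\xi\HH W .
\end{equation}

\begin{theorem}\label{prof}
For some $\ga\in[\frac16,\frac37]$, equation \eqref{ss} has a solution
\begin{equation}\label{Wc}
W_*(\xi)=8\int\frac{\xi y\,d\mu(y)}{(\xi^2+y^2)^2},\qquad c_*(\xi)=-4\int\frac{\xi\,d\mu(y)}{\xi^2+y^2},
\end{equation}
where $\mu\ne0$ is a positive measure on $(1,\infty)$. Moreover $|c_*'|\le\frac34$, the ratio $c_*(\xi)/\xi^\ga$ has a finite negative limit as $\xi\to+\infty$, and
\begin{equation}\label{decay}
|\p^jW_*|+|\p^{j+1}c_*|\le C_j(1+|\xi|)^{\ga-1-j},\qquad j\ge0 .
\end{equation}
\end{theorem}

The proof occupies the rest of this section.

\subsection{The fixed point}
We use the Nevanlinna representation in the following form \cite[Theorem 6.2]{SSV}. Let $F$ be holomorphic on $\mathbb C\setminus(-\infty,0]$, nonnegative and bounded on $(0,\infty)$, with $F(0+)=0$ and with $\im F\ge0$ in the upper half-plane. Then there is a unique positive measure $\nu$ on $(1,\infty)$ such that
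\begin{equation}\label{nev}
F(x)=\int\frac{x}{x+y^2-1}\,d\nu(y),
\end{equation}
and its mass is $F(+\infty)$.

To a positive measure $\nu$ on $(1,\infty)$ of mass at most $1$ we associate
\begin{gather*}
d\mu=\tfrac14(y^2-1)\,d\nu,\qquad\mu_j=\int y^{-j}d\mu,\qquad G(y)=\mu\big((1,y]\big),\\
R(y)=\int\frac{d\mu(y')}{(y+y')^2},\qquad\chi(y)=1-2\big(\mu_2-R(y)\big),\\
\Theta(x)=8\int_1^\infty\frac{G(y)\chi(y)}{y(y^2-1)}\,\frac{x}{x+y^2-1}\,dy .
\end{gather*}
Since $0\le R\le\mu_2\le\frac14$, we have $\frac12\le\chi\le1$, and
\[
\Theta(+\infty)\le8\int_1^\infty\frac{G\,dy}{y(y^2-1)}=4\int\log\frac{y^2}{y^2-1}\,d\mu\le\int d\nu\le1 .
\]
Thus $\Theta$ has the form \eqref{nev}. The square root preserves the upper half-plane, so $\sqrt\Theta$ has this form too, for a measure $\tilde\nu$ of mass at most $1$. We look for a nonzero fixed point of the map $\nu\mapsto\tilde\nu$.

Let $\mathcal M$ be the set of positive measures of mass at most $1$ with $\mu_4\ge21^{-4}$. It is convex and contains the unit mass at $\sqrt2$. Since $(y^2-1)y^{-4}$ belongs to $C_0((1,\infty))$, it is compact and metrizable in the weak$^*$ topology of the dual of this space.

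We claim that $\mathcal M$ is invariant. First,
\[
\Theta'(1)=8\int_1^\infty G\chi\,y^{-5}dy\ge\mu_4 .
\]
Next, $G\le\frac14(y^2-1)$ and $G\le\mu_4y^4$. Taking the geometric mean,
\[
\Theta(1)\le8\int_1^\infty\frac{G\,dy}{y^3(y^2-1)}\le4\sqrt{\mu_4}\int_1^\infty\frac{dy}{y\sqrt{y^2-1}}=2\pi\sqrt{\mu_4}\,.
\]
Differentiating \eqref{nev} at $x=1$, we conclude that
\[
\tilde\mu_4=\frac{\Theta'(1)}{8\sqrt{\Theta(1)}}\ge\frac{\mu_4^{3/4}}{8\sqrt{2\pi}}\ge\frac{\mu_4^{3/4}}{21}\ge21^{-4}.
\]

The map is also continuous. Let $\nu_i\to\nu$ in $\mathcal M$. Then $G_i\to G$ almost everywhere. Also $\chi_i\to\chi$ pointwise, because $(y'^2-1)(y'^{-2}-(y+y')^{-2})$ vanishes as $y'\to1$ and as $y'\to\infty$. By dominated convergence, $(\sqrt{\Theta_i})'\to(\sqrt\Theta)'$ on $(0,\infty)$. These derivatives are the integrals of the $C_0$ function $(y^2-1)(x+y^2-1)^{-2}$ against $\tilde\nu_i$ and $\tilde\nu$. By the uniqueness in \eqref{nev}, every limit point of $(\tilde\nu_i)$ equals $\tilde\nu$.

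The Schauder--Tychonoff theorem now gives a fixed point $\nu\in\mathcal M$, of mass $\nu_0>0$. For $x=1+\xi^2$ the fixed point equation reads
\[
\Big(\nu_0-4\int\frac{d\mu}{\xi^2+y^2}\Big)^2=\nu_0^2-8\int_1^\infty\frac{G\,(1-2\mu_2+2R)}{y(\xi^2+y^2)}\,dy .
\]
We define $\ga$ by $1+\ga=(1-2\mu_2)/\nu_0$, and then divide $\mu$, $\mu_j$, $G$ and $R$ by $\nu_0$, keeping the same names. This gives
\begin{equation}\label{fp}
\Big(1-4\int\frac{d\mu}{\xi^2+y^2}\Big)^2=1-8\int_1^\infty\frac{G\,(1+\ga+2R)}{y(\xi^2+y^2)}\,dy .
\end{equation}

\subsection{The exponent}
For $j=2,4$, let $R_j$ be the mean of $R$ with respect to the measure $Gy^{-j-1}dy$, whose mass is $\mu_j/j$. Evaluating \eqref{fp} and its derivative with respect to $\xi^2$ at $\xi=0$, we find
\begin{equation}\label{mom}
1-\ga=4\mu_2+2R_2,\qquad3-\ga=16\mu_2+2R_4 .
\end{equation}
Since both $R$ and $y^{-2}$ are decreasing, $0\le R_2\le R_4\le\mu_2$. Moreover, by symmetrization,
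\[
\frac{\mu_2R_2}2=\int_1^\infty\frac{GR}{y^3}\,dy\le\iint\frac{d\mu(y)\,d\mu(y')}{2y^2(y+y')^2}
=\iint\frac{(y^2+y'^2)\,d\mu(y)\,d\mu(y')}{4y^2y'^2(y+y')^2}\le\frac{\mu_2^2}4 ,
\]
so that $R_2\le\mu_2/2$. Hence $\ga<1$ and
\[
\frac{17}5\le\frac{3-\ga}{1-\ga}\le\frac92,\qquad\text{that is,}\qquad\frac16\le\ga\le\frac37 .
\]
Define $W_*,c_*$ by \eqref{Wc}. By \eqref{mom}, $|c_*'|\le4\mu_2\le\frac34$.

\subsection{The behaviour at infinity}
Put $f=-c_*$. An integration by parts gives $f(\xi)=8\int_1^\infty G\,\xi y\,(\xi^2+y^2)^{-2}dy$. Multiplying \eqref{fp} by $\xi^2$ and differentiating, we obtain
\begin{equation}\label{ode}
(\xi-f)f'=\ga f+I,\qquad I(\xi)=16\int_1^\infty\frac{G(y)R(y)\,\xi y}{(\xi^2+y^2)^2}\,dy .
\end{equation}
Let $\xi>0$. Since $0<f\le\frac34\xi$, equation \eqref{ode} shows that $f$ is increasing. From the definitions, $G(y)\le\frac12yf(y)$ and $R(y)\le f(y)/(4y)$. Using $GR\le f(\xi)^2/8$ for $y\le\xi$, and $R\le f(\xi)/(4\xi)$ for $y\ge\xi$, we get $0\le I\le f^2/\xi$. Therefore
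\[
\xi f'/f=\ga+O(f/\xi).
\]
By dominated convergence, $f/\xi\to0$ at infinity. Hence $f=\xi^{\ga+o(1)}$, the error term is integrable with respect to $d\xi/\xi$, and $f/\xi^\ga$ has a finite positive limit. The left-hand side of \eqref{decay} is at most $C_j\int(\xi^2+y^2)^{-1-j/2}d\mu$, so \eqref{decay} follows.

\subsection{The profile equation}
Let $\Lambda(k)=\int_1^\infty e^{-ky}G(y)\,dy$. Since $G\le Cy^{1+\ga}$, we have $k^2\Lambda(k)\le Ck^{-\ga}e^{-k/2}$, and
\[
W_*=4\int_0^\infty k^2\Lambda(k)\sin k\xi\,dk,\qquad c_*'=-4\int_0^\infty k^2\Lambda(k)\cos k\xi\,dk=\HH W_* .
\]
From \eqref{symb} and $\int_0^\infty e^{-\ell y}\ell^2\Lambda(\ell)\,d\ell=R(y)$ we compute
\begin{align*}
S_1(W_*,W_*)&=16\int_0^\infty k\cos k\xi\int_0^\infty\Lambda(k+\ell)\,\ell^2\Lambda(\ell)\,d\ell\,dk\\
&=16\int_0^\infty k\cos k\xi\int_1^\infty e^{-ky}G(y)R(y)\,dy\,dk .
\end{align*}
The integrals converge absolutely because $\ga<\frac12$. It follows that $\HH P_1(W_*,W_*)=2I'$. By \eqref{ident} we also have
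\[
S_0(W_*,W_*)=S_0(c_*',c_*')=-c_*W_*-\HH(c_*c_*'),
\]
where $c_*c_*'\in L^8$ by \eqref{decay}. Now the derivative of \eqref{ode} is the identity in $L^2$
\[
(1-\ga)c_*'+\xi c_*''+(c_*c_*')'+I'=0 .
\]
We apply $-\HH$, which commutes with $\xi\p_\xi$, and obtain \eqref{ss}. Theorem~\ref{prof} is proved.\qed

\section{The linearized equation}\label{linear}

Let $Q_\pm'$ be the differential of $Q_\pm$ at $(W_*,0)$. Linearizing \eqref{amp} about the profile, in self-similar variables, leads to the operator
\[
Lw=-(1-\ga)w-(\xi+c_*)w'-W_*'\int_0^\xi\HH w+Q_+'(w,0)
\]
on $X$. Its domain is $\Dc=\{w\in X:\xi w'\in X\}$, with norm $\|w\|_\Dc=\|w\|+\|\xi w'\|$. Since $\ga<\frac12$, \eqref{decay} shows that $W_*$ belongs to $\Dc$ and to every $H^N$.

\begin{lemma}\label{comp}
The following operators are compact on $X$:
\begin{gather*}
w\mapsto W_*'\int_0^\xi\HH w,\qquad w\mapsto P_j(W_*,w),\\
w\mapsto P_j(w,W_*)-(c_*'w-W_*\HH w).
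\end{gather*}
Moreover, the norm of $Q_-'\colon X\times X\to H^6(\{|\xi|>\xi_0\})$ tends to $0$ as $\xi_0\to\infty$.
\end{lemma}

\begin{proof}
By \eqref{decay} and $|\int_0^\xi\HH w|\le|\xi|^{1/2}\|w\|_2$, the first operator is bounded from $X$ to $(1+\xi^2)^{-1/4}H^7$, which embeds compactly in $X$.

For the other two, let $k$ and $\ell$ be the frequencies of $w$ and $W_*$. By \eqref{symb}, both symbols are bounded by $C\min(1,|\ell/k|)$. Hence the squares of the Hilbert--Schmidt norms on $X$ are at most
\[
C\iint(1+|\ell|)^{12}\min(1,\ell^2/k^2)\,|\widehat{W_*}(\ell)|^2\,dk\,d\ell<\infty .
\]
Consequently, up to compact operators, $Q_-'(w,r)$ is a combination of products of $W_*$ or $c_*'$ with $w,r,\HH w$ or $\HH r$. With \eqref{decay}, this gives the last statement.
\end{proof}

\begin{lemma}\label{lin}
The operator $L$ generates a strongly continuous semigroup on $X$, and:
\begin{enumerate}
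\item There is a bounded operator $K$ on $X$, of finite rank and with range in $C_c^\infty(\R)$, such that $\langle(L-K)w,w\rangle\le-\frac1{15}\|w\|^2$ for $w\in\Dc$.
\item There are $\sigma\in(0,\frac1{400})$, $\sigma_1>0$, a finite rank projection $\Pi$ commuting with the semigroup, with range $X_u\subset\Dc$, and a scalar product on $X_u$ with norm $|\cdot|$, such that
\[
\|e^{sL}(1-\Pi)\|_{\Dc\to\Dc}\le Ce^{-(\sigma+\sigma_1)s},\qquad\big((L+\sigma)y,y\big)\ge\sigma_1|y|^2\quad(y\in X_u).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The function $(\xi+c_*)/\xi$ lies between $\frac14$ and $1$ and has bounded derivatives. Hence $-(\xi+c_*)\p_\xi$ generates a group on $X$ with domain $\Dc$. The operator $L$ is a bounded perturbation of it, and its graph norm is equivalent to $\|\cdot\|_\Dc$. By \eqref{Q0} and Lemma~\ref{comp}, up to a compact operator,
\[
L=-(1-\ga)-(\xi+c_*)\p_\xi-\tfrac52c_*'+\tfrac12W_*\HH .
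\]
The symmetric part of $W_*\HH$ in $L^2$ is $\frac12[W_*,\HH]$, which is a Hilbert--Schmidt operator. Multiplication by a bounded function vanishing at infinity is compact from $H^1$ to $L^2$. Therefore, for $l=0$ and $l=6$, and up to compact quadratic forms on $X$,
\[
\int\p^l(Lw)\,\p^lw=\int\Big(\ga-\tfrac12-2c_*'-l(1+c_*')\Big)|\p^lw|^2 .
\]
For $l=0$ the term containing $c_*'$ is itself compact. For $l=6$ we have $-6-8c_*'\le0$. Since $\ga-\frac12\le-\frac1{14}$, we get $\langle Lw,w\rangle\le-\frac1{14}\|w\|^2+\langle K_0w,w\rangle$ with $K_0$ compact. Approximating $K_0$ in norm gives (1).

By (1), $\|e^{s(L-K)}\|\le e^{-s/15}$, and by Duhamel's formula $e^{sL}-e^{s(L-K)}$ is compact. So the essential growth bound of $e^{sL}$ is at most $-\frac1{15}$. It follows \cite[Corollary IV.2.11 and Theorem V.3.1]{EN} that the spectrum of $L$ with real part at least $-\frac1{16}$ consists of finitely many eigenvalues of finite algebraic multiplicity, and that $e^{sL}=O(e^{-s/16})$ on the complementary spectral subspace.

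Choose $\sigma\in(0,\frac1{400})$ such that no eigenvalue has real part $-\sigma$, and let $\Pi$ be the spectral projection for the eigenvalues with larger real part. The first bound in (2) holds on $X$, hence on $\Dc$, because $L$ commutes with $e^{sL}(1-\Pi)$. The second holds for a suitable scalar product, because all the eigenvalues of $L+\sigma$ on $X_u$ have positive real part.
\end{proof}

We shall also use two estimates for transport terms. If $b(0)=0$, then
\begin{equation}\label{tr}
|\langle bw',w\rangle|\le C\|b'\|_Y\|w\|^2,\qquad\|bw'\|\le C\|b'\|_Y\|w\|_\Dc .
\end{equation}
The first follows from Leibniz's rule and an integration by parts. The second follows from \eqref{mult}, since $b/\xi=\int_0^1b'(\tau\xi)\,d\tau$ satisfies $\|b/\xi\|_Y\le\|b'\|_Y$.

\section{Self-similar variables and blow up}\label{blowup}

In this section we prove Theorem~\ref{main}. We first choose a small number $\rho>0$, and then $\eps_0$ small depending on $\rho$. The constants $C$ are independent of $\rho,\eps,\psi,a$ and of time.

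\subsection{The rescaled equations}
For $s\ge0$ let
\[
\delta=e^{-s},\qquad\la=\eps e^{-\ga s},\qquad\xi=\al/\delta,\qquad t=T\big(1-e^{-(1-\ga)s}\big),
\]
so that $dt/ds=\delta/\la=(1-\ga)(T-t)$. Since $\ga/56>\sigma$, we may assume that
\begin{equation}\label{small}
\la^{1/56}\le\rho^2e^{-\sigma s}.
\end{equation}
We define functions $w,r,b,b_-$ of $(\xi,s)$ by
\[
W_+=\frac\la\delta(W_*+w),\qquad W_-=\frac\la\delta\,r,\qquad c_+=\la(c_*+b),\qquad c_-=\la b_- .
\]
Then $b(0,s)=0$ and $b_-=c_*+b-2h/\la$.

The problem is invariant under a simultaneous dilation of space and time. At a fixed time, dilation by the factor $1/\delta$ leaves the values of $\theta,u,h,c_\pm$ unchanged, and turns $W_+$ and $W_-$ into $\la(W_*+w)$ and $\la r$. We can thus apply Lemma~\ref{exp} to the dilated solution, as long as $\|w\|,\|r\|\le1$ and $\|(\theta,u,\log h)\|_\infty\le\eta_0$. It gives
\begin{gather}
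\|\p_\xi b-\HH w\|_Y+\|\p_\xi b_-+\HH r\|_Y\le C\la^{1/2},\label{b}\\
\frac{dt}{ds}\,\|D_+(\theta,u,\log h)\|_\infty\le C\big(\|r\|+\la^{1/2}\big).\label{sup}
\end{gather}
By \eqref{ss}, the equations \eqref{W} become
\begin{align}
w_s&=Lw-bw_\xi+\mathcal R_+,\label{w}\\
r_s&=-(1-\ga)r-(\xi+b_-)r_\xi+P(W_*,W_*)+Q_-'(w,r)+\mathcal R_- ,\label{r}
\end{align}
where, by \eqref{e3}, \eqref{tr} and \eqref{b},
\begin{equation}\label{R}
\|\mathcal R_+\|\le C\big(\|r\|+\|w\|^2+\la^{1/2}\big),\quad\|\mathcal R_-\|\le C\big(\|r\|^2+\|w\|^2+\la^{1/2}\big).
\end{equation}

\subsection{The initial data}
Let $y_1,\dots,y_J$ be an orthonormal basis of $X_u$. Second derivatives of test functions are dense in $X$, so we can fix $\vphi_j\in C_c^\infty(\R)$ with
\[
\|2\vphi_0''-W_*\|+\sum_{j=1}^J\|2\vphi_j''-\rho y_j\|\le\rho^2 .
\]
For the data \eqref{data} we have $\theta=\arctan(\eps\vphi'(x_1(\al)))$ and $V=-\sin\theta$, hence
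\[
W_\pm=\big(h\pm(\cos\theta-U)\big)\kappa\qquad\text{at }t=0 .
\]
As $\eps\to0$, we have $\theta/\eps\to\vphi'$ and $U,\log h\to0$ in $H^7$, uniformly for $\vphi$ bounded in $H^9$. Thus, for $\eps_0$ small and all $|a|\le1$,
\begin{equation}\label{init}
\Big\|w(0)-\rho\sum_ja_jy_j\Big\|+\|r(0)\|+\|(\theta,u,\log h)(0)\|_\infty\le2\rho^2 .
\end{equation}

The term $bw_\xi$ in \eqref{w} loses a derivative, so Duhamel's formula cannot be applied directly. Given the solution, we define $w_2\in C(\Dc)\cap C^1(X)$ by
\[
\p_sw_2=(L-K)w_2+Kw,\qquad w_2(0)=\rho\sum_ja_jy_j ,
\]
and set $w_1=w-w_2$. Then
\begin{align}
\p_sw_1&=(L-K)w_1-b\,\p_\xi w_1-b\,\p_\xi w_2+\mathcal R_+,\label{w1}\\
\p_sw_2&=Lw_2+Kw_1 .\label{w2}
\end{align}
Finally we put $y(s)=\rho^{-1}e^{\sigma s}\,\Pi w_2(s)$, so that $y(0)=\sum_ja_jy_j$.

\subsection{The a priori estimate}

\begin{lemma}\label{boot}
As long as $|y(s)|\le1$, the solution exists, is smooth, and satisfies
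\begin{equation}\label{concl}
\|r\|+\|w_1\|+\|(1-\Pi)w_2\|_\Dc\le C\rho^2e^{-\sigma s},\qquad\|(\theta,u,\log h)\|_\infty\le C\rho^2 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{init} and a continuity argument, we may assume that \eqref{concl} holds with the right-hand sides replaced by $\rho e^{-\sigma s}$ and $\eta_0/2$. Together with $|y|\le1$, \eqref{small} and \eqref{b}, this gives
\begin{equation}\label{hyp}
\|w\|+\|r\|+\|w_2\|_\Dc+\|\p_\xi b\|_Y+\|\p_\xi b_-\|_Y\le C\rho e^{-\sigma s}.
\end{equation}
The energy inequalities below concern transport equations with smooth Lipschitz velocities and sources in $X$. They are justified as usual by mollification and truncation.

\emph{Estimate of $r$.} The source $P(W_*,W_*)$ in \eqref{r} is not small. However, it decays in $\xi$, and $r$ crosses it with speed of order $1/\la$. To use this we set $\Omega=2+\arctan\xi$ and
\[
\mathcal E=\int\Omega\,\big(r^2+|\p^6r|^2\big)\,d\xi,\qquad\mathcal G=\int\Omega'\,\big(r^2+|\p^6r|^2\big)\,d\xi .
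\]
Note that $\mathcal E$ is comparable to $\|r\|^2$. Since $|c_*+b|\le|\xi|$ and $h\ge\frac12$,
\[
\tfrac12\,\Omega'\,(\xi+b_-)\le\Omega'\Big(|\xi|-\frac1{2\la}\Big)\le\la-\frac{\Omega'}{4\la}\,.
\]
With $f=P(W_*,W_*)+Q_-'(w,r)$, we deduce from \eqref{r} and \eqref{hyp} that
\[
\frac12\frac{d\mathcal E}{ds}+\frac{\mathcal G}{4\la}\le\Big(\ga-\frac12+C\rho\Big)\mathcal E+C\|\mathcal R_-\|\,\|r\|+\int\Omega\,\big(fr+\p^6f\,\p^6r\big)\,d\xi .
\]
We split the last integral at $|\xi|=\la^{-1/4}$. Since $\|f\|\le C$, the inner part is at most
\[
C\la^{-1/4}\mathcal G^{1/2}\le\frac{\mathcal G}{4\la}+C\la^{1/2}.
\]
By \eqref{ss} and \eqref{decay}, $P(W_*,W_*)$ and its derivatives are $O(|\xi|^{\ga-1})$. So its $H^6$ norm on the outer region is at most $C\la^{(1-2\ga)/8}\le C\la^{1/56}$. By Lemma~\ref{comp}, the corresponding norm of $Q_-'(w,r)$ is at most $\rho(\|w\|+\|r\|)$ if $\eps_0$ is small. Using \eqref{small}, \eqref{R}, \eqref{hyp} and $\ga-\frac12\le-\frac1{14}$, we arrive at
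\[
\frac{d\mathcal E}{ds}\le-\frac{\mathcal E}{10}+C\rho^4e^{-2\sigma s}.
\]
With \eqref{init}, this gives $\|r\|\le C\rho^2e^{-\sigma s}$.

\emph{Estimate of $w_1$ and $w_2$.} Now \eqref{R} gives $\|\mathcal R_+\|\le C\rho^2e^{-\sigma s}$. From \eqref{w1}, Lemma~\ref{lin}(1), \eqref{tr} and \eqref{hyp},
\[
\frac12\frac d{ds}\|w_1\|^2\le-\frac1{16}\|w_1\|^2+C\rho^2e^{-\sigma s}\|w_1\| .
\]
Hence $\|w_1\|\le C\rho^2e^{-\sigma s}$. Since $K$ is bounded from $X$ to $\Dc$ and $(1-\Pi)w_2(0)=0$, equation \eqref{w2} and Lemma~\ref{lin}(2) yield
\[
\|(1-\Pi)w_2(s)\|_\Dc\le C\int_0^se^{-(\sigma+\sigma_1)(s-s')}\|w_1(s')\|\,ds'\le C\rho^2e^{-\sigma s}.
\]

\emph{The uniform bound and continuation.} Integrating \eqref{sup} along the characteristics of $D_+$ gives the second inequality in \eqref{concl}. For $\rho$ small, all the assumptions of the continuity argument have been improved.

On bounded intervals of $s$, \eqref{e0} bounds $\theta_\al$, $V_\al$ and $n$ in $H^2$. Since $\|A\|_\infty\le C+\|V\|_2\|\kappa\|_2$, equations \eqref{red} and Gronwall's lemma bound $(\theta,V)$ in $L^2$ as well. By Lemma~\ref{lwp}, the solution can be continued.
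\end{proof}

\subsection{Proof of Theorem \ref{main}}
Fix $\eps$ and $\psi$. By \eqref{w2} and Lemma~\ref{boot}, as long as $|y|\le1$ we have $y_s=(L+\sigma)y+O(\rho)$. For $\rho$ small, Lemma~\ref{lin}(2) gives
\begin{equation}\label{out}
\frac d{ds}|y|^2>0\qquad\text{at the first time when }|y|=1 .
\end{equation}
Suppose that such a time $s_*(a)\ge0$ exists for every $a$ in the closed unit ball. By \eqref{out} and the continuous dependence in Lemma~\ref{lwp}, $s_*$ is continuous, and it vanishes when $|a|=1$. Then $a\mapsto y(s_*(a))$ is a retraction of the ball onto its boundary, contrary to Brouwer's theorem.

Hence for some $a$ we have $|y(s)|<1$ for all $s\ge0$. By Lemma~\ref{boot}, the corresponding solution is smooth on $[0,T)$, and $\|w\|+\|r\|\le C\rho e^{-\sigma s}$.

The line $\al=0$ is a characteristic of $D_+$, so \eqref{sup} shows that $h_*$ exists. By \eqref{e0} we have $|\p_\xi\log h|\le C\la$, and so $h(\delta\xi,t)\to h_*$ locally uniformly in $\xi$. Statement (2) now follows from the decay of $W_*$ and the identity
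\[
(T-t)\,\kappa(\delta\xi,t)=\frac{(W_*+w+r)(\xi,s)}{2(1-\ga)\,h(\delta\xi,t)}\,.
\]

It remains to bound the H\"older seminorm of ${\bf f}=(\theta,u,\log h)$. Consider two points at distance $l\le1$ at time $s$. By \eqref{e0}, $|{\bf f}_\al|\le C\eps\delta^{\ga-1}$. If $l\le\delta$, the values of ${\bf f}$ at these points thus differ by at most $C\eps l^\ga$.

Otherwise $l=e^{-s_0}$ with $0\le s_0<s$, and we follow the two characteristics of $D_+$ back to time $s_0$. Since $\p_\xi(c_*+b)$ is bounded in $L^2$ by \eqref{e0}, their distance $\Delta$ in the variable $\al$ satisfies $|d\Delta/ds|\le C(\delta\Delta)^{1/2}$. Hence $\Delta(s_0)\le Cl$, and at time $s_0$ the values of ${\bf f}$ differ by at most $C\eps l^\ga$. By \eqref{sup} and \eqref{concl}, each of them changes by at most $C\rho^2e^{-\sigma s_0}=C\rho^2l^\sigma$ between $s_0$ and $s$.

We conclude that $\|{\bf f}\|_{C^\sigma}\le C\rho^2$ on $[0,T)$, which gives (1) when $\rho$ is small.\qed

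\appendix
\section{}

Let $\mathsf M$ be the uncentered maximal operator, which is bounded on $L^2$. By the definition of $a_{[j]}$, Hardy's inequality and an integration by parts in $\tau$,
\begin{gather}
|a_{[j]}|\le|a|_{[0]}\le\mathsf Ma(\al),\qquad\big\||a|_{[0]}(\al,\cdot)\big\|_2\le2\|a\|_2,\label{hardy}\\
\p_\al a_{[j]}=(a')_{[j+1]}=\frac{a(\al)-(j+1)a_{[j]}}{\al-\be}\,.\label{da}
\end{gather}
For a function $E(\al,\be)$ and $l\ge0$ we set
\[
[E]_l=\sup_\al\Big\|\frac{E(\al,\be)-E(\al,\al)}{\al-\be}\Big\|_{L^2_\be}+\sum_{i=1}^{l+1}\Big\|\sup_\be|\p_\al^iE|\Big\|_{L^2_\al}.
\]
By \eqref{hardy}, each of the functions $\phi(\al)$, $\phi(\be)$ and $\phi_{[0]}$ has $[\,\cdot\,]_l\le C\|\phi'\|_{H^l}$. Sobolev's inequality in $\al$ gives $\|\p_\al^iE\|_\infty\le C[E]_i$ for $i\ge1$. By Leibniz's rule, $\|E\|_\infty+[E]_l$ is therefore an algebra norm, up to a constant, and by the chain rule it controls $1/E$ when $|E|\ge\frac12$. In these product and chain rules, each term contains at least one seminorm and at most one seminorm of the highest order $l$. The functions $E$ of Sections~\ref{interface} and~\ref{second} are products of $1/Z$ or $1/\bar Z$ with powers of $z_\al$ and $h$, evaluated at $\al$ or $\be$. This gives the bounds on $[E]_l$ used there.

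\begin{lemma}\label{app}
For $j,l\ge0$ there is a constant $C$ such that
\begin{gather}
\|P_j(a,f)\|_2\le C\min\big(\|a\|_2\|\hat f\|_1,\ \|\hat a\|_1\|f\|_2\big),\label{A1}\\
\big\|\p^{l+1}S_j^E(a,f)-E(\al,\al)P_{j+l}(\p^la,f)\big\|_2\le C\sum_{i=0}^l[E]_i\|a\|_{H^{l-i}}\|f\|_2,\label{A2}\\
\|P_j(\phi a,f)-\phi P_j(a,f)\|_2\le C\|\phi'\|_2\|a\|_2\|f\|_2 .\label{A3}
\end{gather}
\end{lemma}

\begin{proof}
Estimate \eqref{A1} follows from \eqref{symb} and Young's inequality.

For \eqref{A2} we may assume that $a$ is smooth, and we differentiate the kernel $Ea_{[j]}$ by Leibniz's rule. The terms in which $E$ is differentiated are multiples of $\p_\al^{i+1}E\cdot(\p^{l-i}a)_{[j+l-i]}$ with $0\le i\le l$. By \eqref{hardy} and the Cauchy--Schwarz inequality, their contributions are bounded pointwise by
\[
C\sup_\be|\p_\al^{i+1}E|\;\|\p^{l-i}a\|_2\|f\|_2 .
\]
The remaining term is $E\,\p_\al(\p^la)_{[j+l]}$. By \eqref{da}, replacing $E$ by $E(\al,\al)$ changes it by at most
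\[
C\,\mathsf M(\p^la)(\al)\,\frac{|E(\al,\be)-E(\al,\al)|}{|\al-\be|}\,,
\]
and the contribution of this error has $L^2$ norm at most $C[E]_0\|\p^la\|_2\|f\|_2$.

Finally, by \eqref{da}, the operator in \eqref{A3} has kernel
\[
\frac{j+1}\pi\,\frac{\phi(\al)a_{[j]}-(\phi a)_{[j]}}{\al-\be}\,,
\]
whose modulus is at most $C\,\mathsf M\phi'(\al)\,|a|_{[0]}$. We conclude by \eqref{hardy}.
\end{proof}

\end{document}
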